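\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{thm-restate}
\usepackage{hyperref,cleveref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\vol}{\textup{vol}}
\newcommand{\rk}{\textup{rank}}

\begin{document}

\title{Deterministic Directed Hopsets in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic almost-linear time algorithm that computes a $(1+\epsilon)$-approximate hopset of a weighted directed graph with hopbound $n^{1/2+o(1)}$. Previous constructions with these guarantees were all randomized. The algorithm is combinatorial, and rests on a way to cut many vertex sets at once so that every short path either crosses few of the cuts or can be shortcut.
\end{abstract}

\section{Introduction}

A \emph{$(\beta,\epsilon)$-hopset} of a weighted directed graph $G$ is a set $H$ of extra weighted edges that does not decrease any distance, and such that every finite distance is attained in $G\cup H$, up to a factor $1+\epsilon$, by a path with at most $\beta$ edges~\cite{Coh00}. Hopsets are a standard tool in parallel, distributed, streaming and dynamic shortest path algorithms. Random sampling gives a hopset with $\tilde O(n)$ edges and \emph{hopbound} $\beta=\tilde O(\sqrt n)$ in $\tilde O(m\sqrt n)$ time~\cite{UY91}. Near-linear time constructions came much later. Fineman~\cite{Fin18} and Jambulapati, Liu, and Sidford~\cite{JLS19} treated \emph{shortcut sets}, which preserve only reachability, and Cao, Fineman, and Russell~\cite{CFR20} extended their method to hopsets with hopbound $n^{1/2+o(1)}$. All three algorithms choose their pivots at random. To our knowledge, it was open whether a deterministic almost-linear time algorithm can achieve even hopbound $n^{0.99}$. We show that it can achieve the randomized bound.

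\begin{theorem}\label{thm:main}
Let $G$ be a directed graph with edge weights in $\{0,1,\ldots,W\}$, and let $2^{-(\log n)^{1/3}}\le\epsilon\le1$. There is a deterministic algorithm that computes an $(n^{1/2+o(1)},\epsilon)$-hopset of $G$ with $n^{1+o(1)}\log(nW)$ edges in $m^{1+o(1)}\log(nW)$ time.
\end{theorem}

On graphs that are not sparse, recent randomized algorithms use fast matrix multiplication to go below hopbound $\sqrt n$~\cite{ABPS26,HLMT26}. For polynomially bounded weights and any $1\le x\le n$, Hoppenworth, Li, Mahabadi, and Tarnawski~\cite[Theorem~23]{HLMT26} obtain hopbound $\sqrt{n/x}\cdot n^{o(1)}$ with $\tilde O(nx)$ edges in $\tilde O(m+nx^{\omega-1})$ time. We match this entire trade-off deterministically, up to $n^{o(1)}$ factors (\Cref{thm:tradeoff}). We note that our construction is sequential, and that its overhead in size and time is subpolynomial rather than polylogarithmic.

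\paragraph{Related work.}
With more time, hopsets of near-linear size can have hopbound $\tilde O(n^{1/3})$~\cite{KP22,BW23}. Bals, Dadush, Hoppenworth, Nazari, and Rao~\cite{BDH26} construct hopsets with hopbound $O(\beta)$ in $\tilde O_\epsilon(mn/\beta)$ time, and also give deterministic constructions of shortcut sets. Greedy algorithms construct hopsets deterministically in polynomial time~\cite{BRR10,BBB25}. For reachability alone, chain covers give hopbound $O(\sqrt n)$ in almost-linear time (see~\cite{Cac23,BBB25}), using minimum-cost flow, which is now deterministic~\cite{BCK23}. That approach reroutes a path along a chain, which can be much longer than the part of the path that it replaces, so it does not preserve distances. With all weights zero, \Cref{thm:main} gives a deterministic shortcut set that uses no flow computation.

\subsection{Our Techniques}

Like earlier algorithms, ours selects \emph{pivots}, joins them to all other vertices of the current subgraph, and recurses on smaller subgraphs. If a path has a short detour through a pivot, called a \emph{bridge}, then two hopset edges can replace it. To reach hopbound $n^{1/2+o(1)}$, it suffices to shrink the subgraphs by a factor $K^2$ while splitting every short path without a bridge into roughly $K$ pieces. The randomized algorithms do not guarantee that subgraphs shrink at all. They instead shrink the set of ancestors and descendants of each path. The algorithm never sees this set, but a random sample hits it. We make the subgraphs themselves shrink.

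We maintain a family of overlapping vertex sets and refine it in rounds. Call a vertex \emph{heavy} for a set if its in-ball and its out-ball both contain a $1/C$ fraction of the set, where $C=K^{o(1)}$. We grow balls in both directions at once and keep the one that finishes first, together with some padding. This step, and the resulting division into a light and a heavy case, are from Li's padded decomposition~\cite{Li25}. We add \emph{ranks} to the ball growing, so that if no heavy vertex is found, then the set is covered by clusters that are $C$ times smaller, and a short path changes cluster only $O(\log n)$ times.

The main difficulty is the heavy case. Suppose that $T\approx K^2$ sets each have a heavy vertex. We can shrink each set by any cut that separates the in-ball of its heavy vertex from the out-ball. But a single path might cross all $T$ cuts, and we can afford only about $\sqrt T$ crossings. We therefore choose the cuts jointly. The distances to and from the $T$ heavy vertices give $2T$ functions on the vertices. We select about $\sqrt T$ of them by a greedy hitting set, and cut each set at a threshold defined by the selected functions and by its own heavy vertex. Each selected function causes few crossings on a given path, even though all the sets use it. For the remaining crossings, we adapt Fineman's observation that among any two ancestors of a path, one eliminates the other~\cite{Fin18,JLS19}. The point is that we apply it only to the $T$ heavy vertices. All the relevant distances can then be computed, and sampling is no longer needed.

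The rest uses known ideas. Vertices near a cut are placed on both sides, as with the fringe vertices of~\cite{Fin18} and the padding of~\cite{Li25}, and clusters are charged to their kernels as in sparse covers~\cite{AP90}. We control the error by decreasing the radius at each level of recursion, following~\cite{CFR20}. For the trade-off, we end the recursion with matrix multiplication, following~\cite{ABPS26,HLMT26}.

\subsection{Preliminaries}

Throughout, $G=(V,E,w)$ has $n$ vertices, $m$ edges, and weights in $\{0,1,\ldots,W\}$ with $W\ge1$. We assume that $n$ exceeds a constant and that no vertex is isolated. Logarithms are in base $2$, and arithmetic on $O(\log(nW))$-bit numbers takes constant time. For $X\subseteq V$, let $d_X(u,v)$ be the distance from $u$ to $v$ in $G[X]$. The \emph{out-ball} of radius $r$ around $s$ consists of the vertices at distance at most $r$ from $s$, and the \emph{in-ball} of those at distance at most $r$ to $s$.

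We use one measure for both vertices and edges. Let $\delta=\lceil m/n\rceil$, and define the \emph{volume} of $X$ as $\vol(X)=\sum_{v\in X}(1+\lfloor\deg(v)/\delta\rfloor)$, where $\deg(v)$ counts all edges of $G$ incident to $v$. Then $|X|\le\vol(X)$ and $\vol(V)\le3n$, and at most $\delta\,\vol(X)$ edges are incident to $X$. In particular, Dijkstra's algorithm computes a ball $A$ in an induced subgraph in $O(\delta\,\vol(A)\log n)$ time. Note that $\delta n=O(m)$.

To \emph{split} a path into $t$ \emph{pieces} is to remove $t-1$ of its edges. The pieces are vertex-disjoint subpaths, and may be single vertices. A path $P$ can be split into at most $1+w(P)/r$ pieces of weight at most $r$, by repeatedly taking the longest prefix of weight at most $r$.

Let $P$ be an $s$-to-$t$ path in $G[X]$. A vertex $z\in X$ is a \emph{$\rho$-bridge} for $P$ if $P$ has vertices $u$ and $v$, with $u$ equal to or before $v$, such that $d_X(u,z)+d_X(z,v)\le\rho$. In that case,
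\begin{equation}\label{eq:bridge}
d_X(s,z)+d_X(z,t)\le w(P)+\rho.
\end{equation}
A $\rho$-bridge for a subpath of $P$ is also one for $P$.

We fix the parameters
\[ \gamma=(\log n)^{2/3}(\log\log n)^{1/3},\qquad \sigma=(\log n)^{1/3}(\log\log n)^{2/3},\qquad K=2^{\lceil\gamma\rceil}. \]
They satisfy $\log\log n\le\sigma\le\gamma$ and
\begin{equation}\label{eq:parameters}
\frac{\log n}{\gamma}\cdot\sigma=\gamma,\qquad\frac\gamma\sigma\cdot\log\log n=\sigma.
\end{equation}

Finally, let $\omega\ge2$ be a constant such that $k\times k$ matrices can be multiplied in $O(k^\omega)$ operations. We use the following result for the trade-off, but not for \Cref{thm:main}.

\begin{lemma}[Approximate all-pairs distances~\cite{Zwi02}]\label{lem:apsp}
Given $0<\epsilon\le1$ and a directed graph on $k$ vertices with weights in $\{0,1,\ldots,W\}$, a deterministic algorithm computes estimates $\hat d$ with $d(u,v)\le\hat d(u,v)\le(1+\epsilon)d(u,v)$ for all pairs $u,v$ in $\tilde O(k^\omega\epsilon^{-1}\log(2W/\epsilon))$ time.
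\end{lemma}

\section{Directed Hopsets}

We first state the decomposition that forms one level of our recursion. Its main feature is the relation between properties~(\ref{item:small}) and~(\ref{item:path}): up to the lower-order factor $Q$, a path is split into only the square root of the factor by which the sets shrink.

\begin{restatable}[Square-root decomposition]{theorem}{Decomposition}\label{thm:decomposition}
There is an integer $Q=2^{O(\sigma)}$, depending only on $n$, for which the following holds. Given a nonempty set $X\subseteq V$ and a radius $r>0$, a deterministic algorithm finds, in $K^{O(1)}\delta\,\vol(X)$ time, a set of pivots $Z\subseteq X$ and nonempty sets $X_1,\ldots,X_k\subseteq X$ such that
\begin{enumerate}
\item $\vol(X_j)\le\vol(X)/K^2$ for each $j$.\label{item:small}
\item $|Z|\le QK^2$ and $\vol(X_1)+\cdots+\vol(X_k)\le Q\,\vol(X)$.\label{item:total}
\item Every path in $G[X]$ of weight at most $r$ either has a $(Qr)$-bridge in $Z$, or can be split into at most $QK$ pieces, each contained in some $X_j$.\label{item:path}
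\end{enumerate}
\end{restatable}

We prove \Cref{thm:decomposition} in \Cref{sec:decomposition}. Here we use it to obtain the following theorem. Since $2^{O(\gamma)}=n^{o(1)}$, its case $x=1$ is \Cref{thm:main}.

\begin{theorem}\label{thm:tradeoff}
Let $1\le x\le n$ and $2^{-(\log n)^{1/3}}\le\epsilon\le1$. There is a deterministic algorithm that computes a $(2^{O(\gamma)}\sqrt{n/x},\epsilon)$-hopset of $G$ with $2^{O(\gamma)}nx\log(nW)$ edges in time
\[ 2^{O(\gamma)}\big(m\log(nW)+nx^{\omega-1}\log^2(nW)\big). \]
For $x=1$, the second term is absent and no matrix multiplication is used.
\end{theorem}

Round $\epsilon$ down to a power of two, so that $1/\epsilon=2^{O(\sigma)}$ is an integer. The algorithm treats each scale $\lambda\in\{1,2,4,\ldots,2^{\lceil\log(nW)\rceil}\}$ separately, and the hopset $H$ is the union of the edges added at all scales. Define
\[ L=\left\lceil\frac{\log(3n/x)}{\log(K^2)}\right\rceil,\qquad b_i=\Big(QK\Big(1+\frac{4LQ}{\epsilon}\Big)\Big)^i,\qquad r_i=\frac{\epsilon\lambda}{4LQb_i}. \]
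Here $L$ is the depth of the recursion, and $b_i$ will bound the number of pieces of a path at depth $i$. We have $1\le L=O(\log n/\gamma)$ and $K^L\le K\sqrt{3n/x}$, so (\ref{eq:parameters}) gives
\begin{equation}\label{eq:losses}
Q^L=2^{O(\gamma)}\qquad\text{and}\qquad b_L\le K^L\cdot2^{O(\sigma L)}\le2^{O(\gamma)}\sqrt{n/x}.
\end{equation}
At each scale, we call the following procedure on $(V,0)$.

\paragraph{The procedure at scale $\lambda$ on instance $(X,i)$:}
\begin{enumerate}
\item If $i=L$ and $|X|=1$, then return.
\item If $i=L$ and $|X|>1$, then run \Cref{lem:apsp} on $G[X]$ with accuracy $\epsilon/2$, add an edge $(u,v)$ of weight $\hat d(u,v)$ for each finite estimate, and return.\label{step:apsp}
\item Run \Cref{thm:decomposition} on $X$ with radius $r_i$, obtaining $Z$ and $X_1,\ldots,X_k$.\label{step:decompose}
\item For each $z\in Z$, run Dijkstra's algorithm from $z$ in both directions in $G[X]$. For each $v\in X$, add the edges $(v,z)$ and $(z,v)$ with weights $d_X(v,z)$ and $d_X(z,v)$, omitting those of infinite weight.\label{step:pivots}
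\item Call the procedure on $(X_1,i+1),\ldots,(X_k,i+1)$.
\end{enumerate}

Every added edge weighs at least the distance between its endpoints in $G$, so $H$ does not decrease distances. It remains to bound the hopbound, the error, the size, and the running time.

\begin{lemma}\label{lem:one-scale}
Let $P$ be an $s$-to-$t$ path in $G$ of weight at most $\lambda$. Then $G\cup H$ has an $s$-to-$t$ walk with at most $6b_L$ edges and weight at most $(1+\epsilon/2)w(P)+\epsilon\lambda/4$. If $w(P)=0$, then the weight of this walk is an integer.
\end{lemma}
\begin{proof}
We split $P$ in stages $i=0,1,\ldots,L$. Each piece is either \emph{retired} or \emph{active}. At stage $i$, there are at most $b_i$ active pieces, and each is assigned to an instance $(X,i)$ such that $X$ contains it. At stage $0$, the only piece is $P$, and it is assigned to $(V,0)$.

Consider a stage $i<L$ and an active piece $P'$ assigned to $(X,i)$. Tentatively split $P'$ into at most $1+w(P')/r_i$ \emph{segments} of weight at most $r_i$. If some segment has a $(Qr_i)$-bridge $z$ among the pivots of this instance, then we undo the tentative split and retire all of $P'$. By (\ref{eq:bridge}), step~(\ref{step:pivots}) provides a walk of at most two edges through $z$ that joins the endpoints of $P'$ and has weight at most $w(P')+Qr_i$. Otherwise, property~(\ref{item:path}) splits each segment into at most $QK$ pieces, each contained in a child instance, and these are active at stage $i+1$. The active pieces have total weight at most $\lambda$, so the number of active pieces at stage $i+1$ is at most
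\[ (b_i+\lambda/r_i)\cdot QK=b_i(1+4LQ/\epsilon)\cdot QK=b_{i+1}. \]

Now replace each retired piece by its walk through a pivot. Each piece $P'$ that is active at stage $L$ is either a single vertex, or can be replaced by one edge from step~(\ref{step:apsp}) of weight at most $(1+\epsilon/2)w(P')$. Keep the edges of $P$ between consecutive pieces. There are at most $b_0+\cdots+b_L\le2b_L$ pieces, so the resulting walk has at most $6b_L$ edges. The retired pieces contribute a total error of at most $\sum_{i<L}b_i\cdot Qr_i=\epsilon\lambda/4$.

If $w(P)=0$, then the edges used from step~(\ref{step:apsp}) have weight $0$. All other edges of the walk have integer weights.
\end{proof}

\begin{lemma}\label{lem:hopset}
$H$ is a $(2^{O(\gamma)}\sqrt{n/x},\epsilon)$-hopset of $G$.
\end{lemma}
\begin{proof}
Let $P$ be a shortest path, so $w(P)\le nW$. If $w(P)\ge1$, then apply \Cref{lem:one-scale} at the scale with $w(P)\le\lambda<2w(P)$, which gives weight at most $(1+\epsilon)w(P)$. If $w(P)=0$, then apply it at scale $\lambda=1$. The weight is then an integer at most $\epsilon/4$, so it is $0$. The hopbound follows from (\ref{eq:losses}).
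\end{proof}

\begin{lemma}\label{lem:time}
The size of $H$ and the running time are as stated in \Cref{thm:tradeoff}.
\end{lemma}
\begin{proof}
Fix one of the $O(\log(nW))$ scales. By property~(\ref{item:total}), the instances at depth $i$ have total volume at most $3nQ^i$. By (\ref{eq:losses}), the total volume of all instances is therefore $2^{O(\gamma)}n$. On an instance $(X,i)$ with $i<L$, steps~(\ref{step:decompose}) and~(\ref{step:pivots}) add at most $2QK^2|X|$ edges and take $K^{O(1)}\delta\,\vol(X)$ time. In total, this is $2^{O(\gamma)}n$ edges and $2^{O(\gamma)}m$ time, which also covers building the induced subgraphs.

By property~(\ref{item:small}), an instance $(X,L)$ has $|X|\le\vol(X)\le3n/K^{2L}\le x$. Step~(\ref{step:apsp}) thus adds at most $x|X|$ edges and takes $2^{O(\gamma)}x^{\omega-1}|X|\log(nW)$ time, and we again sum over the instances. If $x=1$, then this step is never executed.
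\end{proof}

\section{Square-Root Decomposition}\label{sec:decomposition}

We now prove the decomposition theorem, which we recall first.

\Decomposition*

Fix $X$ and $r$ for the whole section, and define
\[ C=2^{\lceil\sigma\rceil},\qquad J=\lceil\log(3n)\rceil+1,\qquad R=\max\{J+2,\lceil2C\ln K\rceil\}. \]
All three are $2^{O(\sigma)}$. The algorithm refines a family of subsets of $X$ for $R$ rounds. A vertex $z$ of a set $S\subseteq X$ is \emph{heavy for $S$} if its in-ball and its out-ball of radius $(J+1)r$ in $G[S]$ both have volume greater than $\vol(S)/C$. How a set is refined depends on whether we find a heavy vertex for it.

\subsection{Light case}\label{sec:light}

Given a nonempty set $S\subseteq X$, the algorithm below either covers $S$ by small clusters or returns a heavy vertex. Each vertex $v\in S$ has two ranks $\rk^+(v)$ and $\rk^-(v)$, which start at $0$ and only increase.

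Let $s$ be a vertex with both ranks $0$. The \emph{forward search} from $s$ computes the sets $A_1\subseteq A_2\subseteq\cdots$ in order, where
\[ A_j=\text{the out-ball of radius $jr$ around $s$ in }G[\{v\in S:\rk^+(v)<j\}]. \]
It \emph{fails} if it computes a set of volume greater than $\vol(S)/C$. Unless it has failed, it \emph{succeeds} at the first index $j$ with $\vol(A_{j+1})\le2\,\vol(A_j)$. We then call $A_j$ the \emph{kernel} and $A_{j+1}$ the \emph{cluster}. The \emph{backward search} is the same, with in-balls and $\rk^-$.

\begin{enumerate}
\item While some vertex $s\in S$ has both ranks $0$:
 \begin{enumerate}
 \item Run the two searches from $s$, alternating between their elementary steps, until one succeeds or both have failed.
 \item If both have failed, then discard all clusters and return $s$.
 \item Otherwise, a search has succeeded at some index $j$. Record its cluster $A_{j+1}$. For each vertex of its kernel $A_j$, set the rank in the direction of this search to $j$.
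 \end{enumerate}
\item Return the recorded clusters.
\end{enumerate}

The kernel contains $s$, so the loop terminates.

\begin{lemma}\label{lem:light-size}
The algorithm takes $O(\delta\,\vol(S)\log^2n)$ time, and all ranks are at most $J$. If it returns a vertex, then this vertex is heavy for $S$. If it returns clusters, then each has volume at most $\vol(S)/C$, and their total volume is at most $4J\,\vol(S)$.
\end{lemma}
\begin{proof}
If a search computes $A_{j+1}$, then the volume has more than doubled at each earlier index, so $2^{j-1}\le\vol(A_j)\le3n$ and $j\le J$. Hence ranks are at most $J$ and radii are at most $(J+1)r$. If both searches from $s$ fail, then $s$ is therefore heavy for $S$.

A cluster has volume at most $\vol(S)/C$ because its search did not fail. Whenever a vertex belongs to a kernel, one of its ranks strictly increases. So the kernels have total volume at most $2J\,\vol(S)$, and the clusters have at most twice that.

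Since the volumes grow geometrically, a search that succeeds with kernel $A_j$ takes $O(\delta\,\vol(A_j)\log n)$ time. The same bound holds for the opposite search, which is stopped at that moment. Summing over the kernels gives $O(\delta\,\vol(S)\log^2n)$. An iteration in which both searches fail takes $O(\delta\,\vol(S)\log n)$ time, and occurs at most once.
\end{proof}

\begin{lemma}\label{lem:light-path}
If the algorithm returns clusters, then every path $P$ in $G[S]$ of weight at most $r$ can be split into at most $2J$ pieces, each contained in a cluster.
\end{lemma}
\begin{proof}
Consider the final ranks. Let $v$ be a vertex of $P$ with $\rk^+(v)=j\ge1$, and let $P_v$ be the longest subpath of $P$ that starts at $v$ and has $\rk^+\le j$ on all its vertices. We claim that $P_v$ lies in a cluster. Consider the forward search that set $\rk^+(v)$ to $j$, so that $v\in A_j$. Ranks only increase, so all vertices of $P_v$ had $\rk^+<j+1$ during this search. Since $P_v$ has weight at most $r$, it lies in the cluster $A_{j+1}$.

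Start from the first vertex $v$ of $P$ with $\rk^+(v)\ge1$, if there is one, and make $P_v$ a piece. The next vertex has a strictly larger $\rk^+$, and we repeat from there. This splits the part of $P$ from $v$ onwards into at most $J$ pieces. On the remaining prefix of $P$, every vertex has $\rk^+=0$, and hence $\rk^-\ge1$. The symmetric argument, starting from the last vertex of the prefix, splits it into at most $J$ pieces.
\end{proof}

\subsection{Heavy case}\label{sec:heavy}

Now suppose that we have sets $S_1,\ldots,S_T\subseteq X$, possibly overlapping, and a heavy vertex $z_i$ for each $S_i$. We replace each $S_i$ by two smaller sets $S_i'$ and $S_i''$. In this subsection, $d$ denotes $d_X$, so distances are measured in all of $G[X]$. Let
\[ \Delta=Rr\qquad\text{and}\qquad\rho=13\Delta. \]
Note that $(J+1)r<\Delta$. For each index $i$, define two functions on $X$,
\[ p_i(v)=-\min\{d(z_i,v),\rho\}\qquad\text{and}\qquad q_i(v)=\min\{d(v,z_i),\rho\}. \]
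We call these $2T$ functions \emph{features}, and regard them as distinct even if some coincide. Each feature $f$ takes values in an interval of length $\rho$. By the triangle inequality, it can decrease only slowly along a path:
\begin{equation}\label{eq:slow}
f(v)\ge f(u)-d(u,v)\qquad\text{for all }u,v\in X.
\end{equation}

\begin{enumerate}
\item Compute the distances to and from each $z_i$. For each $i$ and each $v\in S_i$, let $D_i(v)$ be the set of features $f$ with $f(v)-f(z_i)\ge3\Delta$.
\item Find a set $Y$ of features that meets every set $D_i(v)$ of size at least $\sqrt T$, by repeatedly adding a feature that lies in the most such sets not yet met.\label{step:hit}
\item For each $i$:
 \begin{enumerate}
 \item For $v\in X$, let $F_i(v)$ be the maximum of $4\Delta+p_i(v)$ and of $f(v)-f(z_i)$ over all $f\in Y$.
 \item Choose $\theta_i\in\{\Delta,\Delta+2r,\ldots,\Delta+2(R-1)r\}$ to minimize the volume of $\{v\in S_i:\theta_i\le F_i(v)\le\theta_i+r\}$.\label{step:threshold}
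 \item Let $S_i^\circ=\{v\in S_i:d(v,z_i)+d(z_i,v)>\rho\}$, and output
 \[ S_i'=\{v\in S_i^\circ:F_i(v)\le\theta_i+r\},\qquad S_i''=\{v\in S_i^\circ:F_i(v)\ge\theta_i\}. \]
 \end{enumerate}
\end{enumerate}

Inequality~(\ref{eq:slow}) is preserved by adding constants and taking maxima, so each $F_i$ satisfies it too. The thresholds satisfy $\Delta\le\theta_i<\theta_i+r<3\Delta$.

\begin{lemma}\label{lem:heavy-time}
We have $|Y|=O(\sqrt T\log(nT))$, and the algorithm takes $O((T^3+RT)\,\delta\,\vol(X)\log n)$ time.
\end{lemma}
\begin{proof}
Step~(\ref{step:hit}) has to meet at most $T|X|$ sets, each containing at least $\sqrt T$ of the $2T$ features. By averaging, each added feature meets at least a $1/(2\sqrt T)$ fraction of the remaining sets, which bounds $|Y|$. There are at most $2T$ additions, each taking $O(T^2|X|)$ time. The distances need $2T$ runs of Dijkstra's algorithm in $G[X]$, and the rest takes $O((T^2+RT)|X|)$ time.
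\end{proof}

\begin{lemma}\label{lem:heavy-size}
Both $S_i'$ and $S_i''$ have volume at most $(1-1/C)\,\vol(S_i)$, and $\vol(S_i')+\vol(S_i'')\le(1+1/R)\,\vol(S_i)$.
\end{lemma}
\begin{proof}
Since $z_i$ is heavy for $S_i$ and $(J+1)r<\Delta$, the sets $\{v\in S_i:d(z_i,v)<\Delta\}$ and $\{v\in S_i:d(v,z_i)<\Delta\}$ both have volume greater than $\vol(S_i)/C$. We show that $S_i'$ avoids the first and $S_i''$ avoids the second.

If $d(z_i,v)<\Delta$, then $F_i(v)\ge4\Delta+p_i(v)>3\Delta>\theta_i+r$, so $v\notin S_i'$. Now let $d(v,z_i)<\Delta$. We may assume that $v\in S_i^\circ$, so that $d(z_i,v)>12\Delta$ and $4\Delta+p_i(v)<0$. By (\ref{eq:slow}), every feature $f$ has $f(v)-f(z_i)\le d(v,z_i)<\Delta$. Hence $F_i(v)<\Delta\le\theta_i$ and $v\notin S_i''$.

The $R$ candidate intervals in step~(\ref{step:threshold}) are disjoint, so $\vol(S_i'\cap S_i'')\le\vol(S_i)/R$. This gives the bound on the sum.
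\end{proof}

The next lemma is the reason for choosing the cuts jointly. Its bound does not depend on the number of subpaths.

\begin{lemma}\label{lem:heavy-path}
Let $P$ be a path in $G[X]$ of weight at most $r$ with no $\rho$-bridge among $z_1,\ldots,z_T$. Consider vertex-disjoint subpaths of $P$, each assigned to a set $S_i$ that contains it. Call such a subpath \emph{crossing} if it is contained in neither $S_i'$ nor $S_i''$. Then
\begin{enumerate}
\item Each crossing subpath can be split into a piece in $S_i'$ and a piece in $S_i''$.
\item There are $O(R\sqrt T\log(nT))$ crossing subpaths.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider a crossing subpath assigned to $S_i$. It lies in $S_i^\circ$, since otherwise $z_i$ would be a $\rho$-bridge for $P$. It therefore has a vertex $u$ with $F_i(u)<\theta_i$, and a first vertex $v$ with $F_i(v)>\theta_i+r$. By (\ref{eq:slow}) and $w(P)\le r$,
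\begin{equation}\label{eq:after}
F_i>\theta_i\quad\text{at $v$ and at all later vertices of $P$.}
\end{equation}
So $u$ comes before $v$. The part of the subpath before $v$ lies in $S_i'$, and the rest lies in $S_i''$. This proves the first claim. By (\ref{eq:after}), no later subpath assigned to $S_i$ can be crossing, so different crossing subpaths have different indices. Let $I$ be the set of these indices, and write $u_i,v_i$ for the two vertices found above. We classify $i\in I$ by the term that attains the maximum in $F_i(v_i)$, breaking ties arbitrarily.

First, fix $f\in Y$, and suppose that $F_i(v_i)=f(v_i)-f(z_i)$ for $s\ge1$ indices $i\in I$. Each of them has $f(u_i)-f(z_i)\le F_i(u_i)<\theta_i$, and so $f(v_i)-f(u_i)>r$. The corresponding $u_i$-to-$v_i$ portions of $P$ are disjoint, and by (\ref{eq:slow}), $f$ loses at most $w(P)\le r$ in total over the gaps between them. Hence $f$ gains more than $sr-r$ from the start of the first portion to the end of the last. This gain is at most $\rho$, so $s\le13R+1$. Over all $f\in Y$, this accounts for at most $(13R+1)|Y|$ indices.

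Let $I_0$ be the set of the remaining indices, for which $F_i(v_i)=4\Delta+p_i(v_i)$. For $i\in I_0$, we have
\begin{equation}\label{eq:own}
d(z_i,v_i)<3\Delta\qquad\text{and}\qquad|D_i(u_i)|<\sqrt T.
\end{equation}
The first inequality holds because $F_i(v_i)>\Delta$. For the second, $F_i(u_i)<3\Delta$ shows that $Y$ does not meet $D_i(u_i)$, whereas $Y$ meets every such set of size at least $\sqrt T$.

Take distinct $i,k\in I_0$, where the subpath of $i$ comes first. Then $P$ visits $u_i,v_i,u_k,v_k$ in this order. We claim that
\begin{equation}\label{eq:pair}
p_i\in D_k(u_k)\qquad\text{or}\qquad q_k\in D_i(u_i).
\end{equation}
Indeed, $d(z_i,u_k)\le d(z_i,v_i)+r<4\Delta$. Also, $z_k$ is not a $\rho$-bridge for $P$, so $d(u_i,z_k)>\rho-d(z_k,v_k)>10\Delta$. If $d(z_i,z_k)\ge7\Delta$, then $p_i(u_k)-p_i(z_k)\ge7\Delta-4\Delta=3\Delta$, which is the first alternative. Otherwise, $q_k(u_i)-q_k(z_i)\ge10\Delta-7\Delta=3\Delta$, which is the second.

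By (\ref{eq:pair}), each pair of indices in $I_0$ places a feature of one index in the set $D$ of the other, and different pairs give different memberships. Together with (\ref{eq:own}), this yields
\[ \binom{|I_0|}2\le\sum_{i\in I_0}|D_i(u_i)|\le|I_0|\sqrt T, \]
so $|I_0|\le2\sqrt T+1$. Thus $|I|\le(13R+1)|Y|+2\sqrt T+1$, and \Cref{lem:heavy-time} gives the second claim.
\end{proof}

\subsection{Combining the two cases}

We can now prove \Cref{thm:decomposition}. Call a set \emph{large} if its volume exceeds $\vol(X)/K^2$. The algorithm maintains a family $\mathcal S$ of subsets of $X$, with repetitions allowed. Each member $S$ has a counter $t(S)$ for the number of light steps that led to it. Initially, $\mathcal S=\{X\}$, $t(X)=0$ and $Z=\emptyset$. We perform the following round $R$ times, and then output $Z$ and $\mathcal S$.
\begin{enumerate}
\item Run the algorithm of \Cref{sec:light} on each set $S$ that is large at the start of the round. If it returns clusters, then replace $S$ by them, each with counter $t(S)+1$.
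\item Let $S_1,\ldots,S_T$ be the sets for which it returned heavy vertices $z_1,\ldots,z_T$, if there are any. Add these vertices to $Z$, and run the algorithm of \Cref{sec:heavy} once on all these sets. Replace each $S_i$ by $S_i'$ and $S_i''$, both with counter $t(S_i)$, and discard empty sets.
\end{enumerate}

\paragraph{Property~(\ref{item:small}).}
By \Cref{lem:light-size,lem:heavy-size}, and since $C\ge2$, a round replaces each large set by sets with at most $1-1/C$ times its volume. As $(1-1/C)^R\le e^{-2\ln K}=K^{-2}$, no large set remains after $R$ rounds.

\paragraph{Property~(\ref{item:total}).}
A set with counter $t$ has volume at most $\vol(X)/C^t$, and only large sets are replaced. So every counter is at most $t^*=\lceil\log(K^2)/\log C\rceil=O(\gamma/\sigma)$. Let $\Lambda=(4J)^{t^*}$, which is $2^{O(\sigma)}$ by (\ref{eq:parameters}). Consider the sum
\[ \sum_{S\in\mathcal S}\frac{\vol(S)}{(4J)^{t(S)}}. \]
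It starts at $\vol(X)$. Light steps do not increase it, by \Cref{lem:light-size}, and the heavy step of a round multiplies it by at most $1+1/R$, by \Cref{lem:heavy-size}. It therefore stays below $3\,\vol(X)$, and the total volume of $\mathcal S$ stays below $3\Lambda\,\vol(X)$. In particular, there are at most $3\Lambda K^2$ large sets at any time. Hence $T\le3\Lambda K^2$ in every round, and $|Z|\le3R\Lambda K^2$.

\paragraph{Property~(\ref{item:path}).}
Let $P$ be a path in $G[X]$ of weight at most $r$ that has no $(13Rr)$-bridge in the final set $Z$. We maintain a splitting of $P$ in which each piece is assigned to a member of $\mathcal S$ that contains it. Give a piece assigned to $S$ the value $(2J)^{-t(S)}\le1$. Initially, the only piece is $P$, and it has value $1$.

In a light step, \Cref{lem:light-path} replaces a piece by at most $2J$ pieces whose values are $2J$ times smaller, so the total value does not increase. In the heavy step, we apply \Cref{lem:heavy-path} to all pieces assigned to $S_1,\ldots,S_T$. Each crossing piece becomes two pieces of the same value, and the others are only reassigned. The total value thus increases by $O(R\sqrt T\log(nT))=O(R\sqrt\Lambda K\log n)$ per round. Every value is at least $1/\Lambda$, so the final number of pieces is at most
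\[ \Lambda\big(1+O(R^2\sqrt\Lambda K\log n)\big)=2^{O(\sigma)}K. \]
All three properties now hold for a sufficiently large integer $Q=2^{O(\sigma)}$ with $Q\ge13R$.

\paragraph{Running time.}
In each round, the light steps take $O(\Lambda\,\delta\,\vol(X)\log^2n)$ time by \Cref{lem:light-size}, and the heavy step takes $O((T^3+RT)\,\delta\,\vol(X)\log n)$ time by \Cref{lem:heavy-time}. Each of $R$, $T$, $\Lambda$ and $\log n$ is $K^{O(1)}$, so the total is $K^{O(1)}\delta\,\vol(X)$. This completes the proof of \Cref{thm:decomposition}.

\end{document}
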